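\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\be}{\bar{\mathsf{e}}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
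\newcommand{\sz}{\mathsf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title{Global well-posedness of three-dimensional electron MHD in a uniform white noise magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the electron magnetohydrodynamics equations
$$
\partial_tB+\curl\big((\curl B)\times(B+\sigma\dot W_t)\big)=\eta\Delta B,\qquad \dv B=0,\qquad x\in\R^3,
$$
where $W$ is a Brownian motion in $\R^3$ and $\eta\ge0$. The noise is constant in space and does not alter the energy balance. For $\sigma=\eta=0$, Jeong and Oh constructed small compactly supported data in $H^s$, $s>7/2$, for which there is no local $H^s$ solution. We prove that for every $\sigma>0$, every $\eta\ge0$ and every divergence-free initial condition in $L^1\cap H^s$, $s>7/2$, there is a unique solution, and that it is global with probability one. Its $H^s$ norm has moments of all orders, and it depends continuously on the initial condition and on $\eta$. The proof combines a stochastic sewing estimate for three-wave interactions with a local smoothing estimate along the Brownian path.
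\end{abstract}

\tableofcontents

\section{Introduction}

Noise repairs many ill-posed ordinary differential equations, but few examples of this effect are known among the quasilinear equations of fluids and plasmas. This article shows that it occurs, in a strong form, in electron magnetohydrodynamics (EMHD). We study the equation
\begin{equation}\label{EMHD}
\left\{
\begin{aligned}
&dB+\curl\big((\curl B)\times B\big)\,dt+\sigma\sum_{j=1}^3\partial_j\curl B\circ dW^j_t=\eta\Delta B\,dt,\\
&\dv B=0,\qquad B|_{t=0}=B_0,
\end{aligned}
\right.
\end{equation}
on $\R^3$, where $W$ is a standard three-dimensional Brownian motion and $\eta\ge0$ is the resistivity. The stochastic term arises when a spatially uniform external field $\sigma\dot W$ is added to $B$ in the Hall term $\curl((\curl B)\times B)$. The operators $\partial_j\curl$ are skew-adjoint, so this term neither supplies nor removes energy. We show that \eqref{EMHD} is globally well-posed in $L^1\cap H^s$, $s>7/2$, for every $\sigma>0$ and every $\eta\ge0$, in the sense of Theorems~\ref{T:main} and~\ref{T:stab}.

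\medskip

The deterministic picture is very different. For $\eta>0$, local smooth solutions and small global ones were constructed by Chae, Degond and Liu \cite{CDL}, in the wider setting of Hall-MHD. The energy is supercritical by $3/2$ derivatives, and to our knowledge global regularity for large data is open. For $\eta=0$, solutions can form singularities \cite{CW}, and the equation loses a derivative. Jeong and Oh \cite{JO1,JO2} proved that the loss is real. By \cite[Theorem C*]{JO2}, for each $s>7/2$ there are arbitrarily small compactly supported data in $H^s(\R^3)$ which admit no solution in $L^\infty([0,\delta];H^s)$, for any $\delta>0$. The same authors obtained local well-posedness for perturbations of a nonzero constant field which vanish nowhere and satisfy a nontrapping condition \cite{JO3}.

Whether a natural noise can improve the well-posedness of three-dimensional fluid models is a long-standing question; see \cite{FGP,Fl}. For the Navier--Stokes equations, Flandoli and Luo \cite{FL} (in vorticity form) and Agresti \cite{Ag} (in velocity form) proved that transport noise prevents blow-up with high probability. There the noise is chosen according to the size of the data and the desired probability. Superlinear noise can prevent blow-up almost surely \cite{BMX}, but it changes the energy balance. In all these results the deterministic equation is locally well-posed.

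For EMHD the closest results are due to Hu, Peng and Yang. In \cite{HPY1} they replace resistivity by a multiplicative pseudo-differential noise and treat a relaxed model with a weaker nonlinearity. They obtain local solutions in Gevrey spaces, which are global with high probability for small data. The actual non-resistive equation is left open there \cite[Section 6]{HPY1}. In \cite{HPY2} they prove local well-posedness with transport noise when a fractional resistivity of order greater than one is present. Theorem~\ref{T:main} shows that noise does restore well-posedness of the actual non-resistive equation. It does so in Sobolev spaces, globally, for large data, with probability one, and at any intensity.

The mechanism is dispersive. A uniform field carries whistler waves, so \eqref{EMHD} is an equation with white noise dispersion. Such equations were studied by de Bouard and Debussche \cite{dBD} and by Debussche and Tsutsumi \cite{DT}. For semilinear equations, a sufficiently irregular modulation of the dispersion is known to lower the regularity needed for well-posedness \cite{ChG,CGLLO,Ro}, in analogy with the results \cite{Da,CG} for ordinary differential equations. Here the nonlinearity has the same order as the dispersion, and the modulation is only Brownian. We therefore make essential use of the adaptedness of the solution.

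Several of our tools have earlier sources. Stochastic sewing was introduced by L\^e \cite{Le}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} used it to get a priori bounds for an SPDE: they freeze the drift component along the linear flow, bound the error by the time regularity of that same component, and absorb the error. We close our estimates in this way. Conditioning on an earlier time is the device of \cite{Ge,MP}. The passage from free waves to processes of bounded quadratic variation is a stochastic counterpart of the $U^2$--$V^2$ method \cite{HHK}. Weights obtained by integration along bicharacteristics are classical for variable coefficient Schr\"odinger equations \cite{Doi,KPV} and are used for EMHD in \cite{JO3}. The helical decomposition of triads is that of \cite{Wa}.

Finally, we comment on the scope of the result. For $\eta=0$, equation \eqref{EMHD} is invariant in law under $B\mapsto\lambda^2B(\lambda^4t,\lambda x)$. The energy is subcritical for this scaling, which explains why a global result can be expected. We use the transience of $W$ and the assumption $B_0\in L^1$ to control the low frequencies. We make no claim for the torus or for the full Hall-MHD system, and our bounds degenerate as $\sigma\to0$.

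Section~\ref{S:2} contains the statements and an outline of the argument. In Section~\ref{S:3} we derive the main theorems from an estimate on the energy flux. The sewing estimates are in Section~\ref{S:4}. The flux estimate is proved in Section~\ref{S:5} from three regularity lemmas, whose proofs occupy Section~\ref{S:6}. Elementary facts are collected in the appendices.

\medskip
\noindent\textbf{Convention on constants.} The letters $C$ and $c$ stand for large and small positive constants which need not be the same at each occurrence. From Section~\ref{S:3} on, they may depend on the numbers $s$ and $R_0$ of Assumption~\ref{A:1}, but not on the frequencies or on the regularization parameter $\nu$.

\section{Main results}\label{S:2}

\subsection{Well-posedness of electron MHD in a white noise field}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the scalar product of $L^2(\R^3)$, and $\la x\ra=(1+|x|^2)^{1/2}$. Let $\cH^s$ be the set of divergence-free fields in $L^1\cap H^s(\R^3;\R^3)$. Put $A_j=\partial_j\curl$ and
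$$
\cN(f,g)=-\tfrac12\curl\big((\curl f)\times g+(\curl g)\times f\big),\qquad \cN(f)=\cN(f,f).
$$
For divergence-free $f$ we have
\begin{equation}\label{basic}
\cN(f)=-\curl\dv(f\otimes f),\qquad \la\cN(f),f\ra=0,\qquad \sum_jA_j^2f=-\Delta^2f.
\end{equation}
Let $W$ be a Brownian motion with respect to a filtration $(\F_t)$ which satisfies the usual conditions.

\begin{definition}
Let $s>7/2$. An \emph{$H^s$-solution} of \eqref{EMHD} is an adapted divergence-free process $B$ with paths in $C([0,\infty);H^s)$ such that almost surely, for all $t\ge0$,
$$
B_t=B_0+\int_0^t\Big(\eta\Delta B_r+\cN(B_r)-\frac{\sigma^2}2\Delta^2B_r\Big)dr-\sigma\sum_j\int_0^tA_jB_r\,dW_r^j\quad\text{in }H^{s-4}.
$$
\end{definition}

The fourth-order term is the It\^o correction. It produces no dissipation, as \eqref{energy} shows.

\begin{theorem}\label{T:main}
Let $s>7/2$, $\sigma>0$, $\eta\ge0$ and $B_0\in\cH^s$.
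\begin{enumerate}
\item[\rm(i)] Equation \eqref{EMHD} has an $H^s$-solution, unique up to indistinguishability. It is adapted to the completed filtration of $W$, and almost surely
\begin{equation}\label{energy}
\|B_t\|^2+2\eta\int_0^t\|\nabla B_r\|^2dr=\|B_0\|^2,\qquad t\ge0.
\end{equation}
\item[\rm(ii)] Let $T_0,m,R_0\in(0,\infty)$. If $\|B_0\|_{L^1}+\|B_0\|_{H^s}+\eta\le R_0$, then
$$
\E\sup_{t\le T_0}\|B_t\|_{H^s}^m\le C(s,\sigma,T_0,m,R_0).
$$
\end{enumerate}
\end{theorem}

Compactly supported $H^s$ fields are integrable, so the theorem applies to the data of \cite[Theorem C*]{JO2}. Using it for every $s$, we also obtain global smoothness.

\begin{corollary}
If $\sigma>0$, $\eta\ge0$ and $B_0$ is a divergence-free Schwartz field, then almost surely the solution of \eqref{EMHD} belongs to $C([0,\infty);H^s)$ for every $s$.
\end{corollary}

The second theorem gives continuous dependence on the data and includes the limit of vanishing resistivity.

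\begin{theorem}\label{T:stab}
Let $s>7/2$ and $\sigma>0$. Suppose that $B_0^n\in\cH^s$ are bounded in $L^1$ and converge to $B_0$ in $H^s$, and that $0\le\eta_n\to\eta$. Then the corresponding solutions satisfy
$$
\lim_{n\to\infty}\E\sup_{t\le T_0}\|B^n_t-B_t\|_{H^s}^m=0\qquad\text{for all }T_0,m\in(0,\infty).
$$
\end{theorem}

\subsection{Overview of the proofs}

This subsection is informal. Let $\sigma=1$ and $\eta=0$. The operators $S(w)=\exp(-\sum_jw_jA_j)$ are unitary, and the \emph{profile} $v_t=S(-W_t)B_t$ changes only through the nonlinearity. We want to show that little energy reaches frequency $K$ when $K$ is large.

Consider a wave $f$ of frequency $K$ and a wave $g$ of frequency $M\ll K$, and suppose first that their profiles are constant. The nonlinearity costs a factor $K^2$. It oscillates like $e^{-iW_t\cdot\Phi}$ with $|\Phi|\gtrsim KM$, so integration in time gains $(KM)^{-1}$. The two waves also separate quickly, so that their product has size $M^{1/2}K^{-1}$ in $L^2_{t,x}$. The total effect is
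\begin{equation}\label{heur}
K^2\cdot(KM)^{-1}\cdot M^{1/2}K^{-1}=M^{-1/2}.
\end{equation}

Two difficulties remain. First, the profiles are not constant, and an arbitrary time-dependent profile could cancel the oscillation. For adapted profiles we recover \eqref{heur} by sewing, in terms of their dyadic quadratic variation. Each term of the resulting bound contains at most two quadratic variations, and the third factor is controlled by the energy. This is why large data can be treated.

Second, \eqref{heur} is not small when $M$ is bounded. This reflects the quasilinear nature of the equation. We bound the low frequencies pointwise by an integrable weight $V$. A free wave packet of frequency $K$ moves like $KW_t$, and so it spends a time of order $K^{-2}$ in the region where $V$ is concentrated. We prove a version of this property for the nonlinear solution by a commutator argument.

The proof then has four steps.

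\textit{Step 1.} We bound the $V$-weighted norm of the solution by its energy and a small multiple of the quadratic variation of its profile.

\textit{Step 2.} We bound the quadratic variation by the weighted norm and a small multiple of itself.

\textit{Step 3.} We combine the two bounds. The quadratic variation is then controlled by the energy, with the loss of a small power of the frequency.

\textit{Step 4.} We show that the energy flux gains a larger power. This is Proposition~\ref{P:flux}, and summation over frequencies gives the $H^s$ bound.

\section{Proofs of the main results}\label{S:3}

The $A_j$ are commuting skew-adjoint Fourier multipliers. Hence $S(w)=\exp(-\sum_jw_jA_j)$, $w\in\R^3$, is a strongly continuous unitary group on every $H^r$, and it preserves divergence-free fields. Apply It\^o's formula after truncating the frequencies to a ball. It shows that an adapted divergence-free process $B$ with paths in $C([0,\infty);H^s)$ is a solution if and only if $v_t=S(-\sigma W_t)B_t$ satisfies
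$$
\dot v_t=\eta\Delta v_t+S(-\sigma W_t)\cN(S(\sigma W_t)v_t),\qquad v_0=B_0.
$$
Let $\ell^2=\sigma T_0^{1/2}$. The field $T_0\ell^{-2}B(T_0t,\ell x)$ solves \eqref{EMHD} with intensity $1$, resistivity $\eta T_0\ell^{-2}$ and Brownian motion $T_0^{-1/2}W_{T_0t}$. Solutions on different time intervals will be consistent by uniqueness, and for $B_0=0$ the zero field is a solution. We may therefore make the following assumption.

\begin{assumption}\label{A:1}
In the rest of the paper $\sigma=1$, time runs over $[0,1]$, $s>7/2$, $0\ne B_0\in\cH^s$ and $\|B_0\|_{L^1}+\|B_0\|_{H^s}+\eta\le R_0$. We write $S_t=S(W_t)$.
\end{assumption}

The letters $K,M,N$ denote dyadic integers $1,2,4,\dots$. Fix a smooth radial function $0\le\phi\le1$ which equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $P_{\le K}$ be the multiplier with symbol $\phi(\xi/K)$. Put $P_{>K}=1-P_{\le K}$, $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$.

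For $\nu\in[0,1]$ let $\cD=-\eta\Delta+\nu\Delta^2$ and $d_K=\eta K^2+\nu K^4$, and consider
\begin{equation}\label{reg}
\dot v^\nu_t=-\cD v^\nu_t+S_t^{-1}\cN(S_tv^\nu_t),\qquad v^\nu_0=B_0.
\end{equation}

\begin{proposition}[Regularized equation]\label{P:reg}
For $\nu\in(0,1]$, equation \eqref{reg} has a divergence-free solution with paths in $C([0,1];H^s)$, adapted to the filtration of $W$.
\end{proposition}

Given a stopping time $T\le1$, we switch the nonlinearity off at time $T$. Thus $v_t=v_t^\nu$ for $t\le T$, and
\begin{equation}\label{stopped}
\dot v_t=-\cD v_t+\one_{\{t<T\}}S_t^{-1}\cN(S_tv_t).
\end{equation}
The $H^s$ norm of $v$ does not increase after $T$. By \eqref{basic},
\begin{equation}\label{energynu}
\|v_t\|^2+2\int_0^t\la\cD v_r,v_r\ra dr=\|B_0\|^2.
\end{equation}
Define
$$
\se_K^2=\sup_{t\le1}\|P_Kv_t\|^2+d_K\int_0^1\|P_Kv_t\|^2dt.
$$
By \eqref{energynu} and the boundedness of $v$ in $H^s$, we have $\se_K\le C$ and $\sum_K\se_K^2<\infty$.

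\begin{proposition}[Energy flux]\label{P:flux}
There are $\kappa,c_1,C>0$ and, for each $D>0$, a constant $C_D$ with the following property. Let $\nu\in(0,1]$, let $N$ be dyadic, and let $T\le1$ be a stopping time with $\sup_{t\le T}\|v^\nu_t\|_{H^s}\le N^{2s}$. Then, with probability at least $1-C_DN^{-D}$,
\begin{equation}\label{flux}
\se_N^2\le C\|P_NB_0\|^2+N^{-\kappa}\Big(N^{-2s-2}+\sup_{K\ge c_1N}\se_K^2\Big).
\end{equation}
\end{proposition}

Both propositions are proved in Section~\ref{S:5}. Call a sequence $(\varpi_K)$ \emph{slowly growing} if $\varpi_1=1$ and $\varpi_K\le\varpi_{2K}\le2\varpi_K$.

\begin{corollary}[A priori estimate]\label{C:apriori}
Let $(\varpi_K)$ be slowly growing, with $\sum_K\varpi_KK^{2s}\|P_KB_0\|^2\le R_1$. Then for every $m\ge1$ and $\nu\in(0,1]$,
\begin{equation}\label{apriori}
\E\Big(\sum_K\varpi_KK^{2s}\sup_{t\le1}\|P_Kv^\nu_t\|^2\Big)^m\le C(s,R_0,R_1,m).
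\end{equation}
\end{corollary}

\begin{proof}
Let $N_0$ be a large dyadic integer and $T=1\wedge\inf\{t:\|v_t^\nu\|_{H^s}\ge N_0^{2s}\}$. Proposition~\ref{P:flux} applies to every $N\ge N_0$. Outside an event of probability at most $C_DN_0^{-D}$, inequality \eqref{flux} holds for all these $N$. We work outside this event.

For a dyadic $M$, put $w_K=\varpi_{K\wedge M}(K\wedge M)^{2s}$ and $\Sigma=\sum_Kw_K\se_K^2<\infty$. We have $w_K\le K^{2s+1}$, and $w_N\le Cw_K$ whenever $K\ge c_1N$. Use $\se_N\le C$ for $N<N_0$ and \eqref{flux} for $N\ge N_0$. This gives
$$
\Sigma\le CN_0^{2s+1}+CR_1+CN_0^{-\kappa}(1+\Sigma).
$$
Hence $\Sigma\le CN_0^{2s+1}$ if $N_0$ is large. Letting $M\to\infty$, we get $\sup_t\|v_t\|_{H^s}\le CN_0^{s+1/2}<N_0^{2s}$. So $T=1$ and $v=v^\nu$. We have shown that the sum in \eqref{apriori} exceeds $CN_0^{2s+1}$ with probability at most $C_DN_0^{-D}$. Since $D$ is arbitrary, the claim follows.
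\end{proof}

\begin{lemma}[Difference estimate]\label{L:diff}
Let $v,v'\in C([0,1];H^s)$ be divergence-free solutions of \eqref{reg} for the same path of $W$, with data $(B_0,\eta,\nu)$ and $(B_0',\eta',\nu')$, where $\nu,\nu'\in[0,1]$. Put $\Upsilon=\sup_t(\|v_t\|_{H^s}+\|v'_t\|_{H^s})$. Then
$$
\sup_{t\le1}\|v_t-v_t'\|^2\le Ce^{C\Upsilon}\big(\|B_0-B_0'\|^2+(|\eta-\eta'|+|\nu-\nu'|)\Upsilon^2\big).
$$
\end{lemma}

\begin{proof}
Put $B=Sv$, $B'=Sv'$, $Z=B-B'$ and $J'=\curl B'$. Then
$$
\cN(B)-\cN(B')=-\curl((\curl Z)\times B)+J'\cdot\nabla Z-Z\cdot\nabla J'.
$$
The first two terms are orthogonal to $Z$. Also $\|\nabla J'\|_{L^\infty}\le C\Upsilon$, because $s>7/2$. The dissipative terms contribute at most $|\la(\cD-\cD')v',v-v'\ra|\le C(|\eta-\eta'|+|\nu-\nu'|)\Upsilon^2$ to $\frac12\frac d{dt}\|v-v'\|^2$. Gr\"onwall's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
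Uniqueness follows from Lemma~\ref{L:diff} with $\nu=\nu'=0$. By the same lemma and Corollary~\ref{C:apriori} with $\varpi\equiv1$, the family $v^\nu$ is Cauchy in probability in $C([0,1];L^2)$ as $\nu\to0$. Its limit $v^0$ is adapted to the completed filtration of $W$. By Fatou's lemma, \eqref{apriori} holds for $\nu=0$ as well. This gives (ii). It also shows that $P_{\le K}v^0\to v^0$ in $H^s$ uniformly in time, so $v^0$ has paths in $C([0,1];H^s)$.

By interpolation, $v^\nu\to v^0$ in probability in $C([0,1];H^2)$. The map $\cN:H^2\to L^2$ is continuous by \eqref{basic}, so $v^0$ solves \eqref{reg} with $\nu=0$. Thus $B=Sv^0$ is a solution, and \eqref{energy} follows from \eqref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stab}]
By Theorem~\ref{T:main}(ii) and Lemma~\ref{L:diff}, $B^n\to B$ in probability in $C([0,1];L^2)$. The initial conditions form a compact subset of $H^s$. Hence there is a slowly growing sequence $\varpi_K\to\infty$ for which they all satisfy the hypothesis of Corollary~\ref{C:apriori}, with the same $R_1$. By \eqref{apriori} with $\nu=0$, we have $\E\sup_t\|P_{>K}B^n_t\|_{H^s}^2\le C/\varpi_K$ uniformly in $n$, and likewise for $B$. So the convergence holds in probability in $C([0,1];H^s)$. The uniform moment bounds complete the proof.
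\end{proof}

\section{Stochastic sewing estimates}\label{S:4}

\subsection{Statements of the sewing estimates}

From now on $N$ is a large parameter. We use a variant of the stochastic domination of \cite{EKY}. We write $Y\prec Z$ if for all $\eps,D>0$
$$
\P\big(|Y|>N^\eps Z+N^{-D}\big)\le C_{\eps,D}N^{-D},
$$
uniformly in all deterministic indices, such as frequencies, times and $\nu$. Powers of $\log N$ are absorbed by $\prec$. By the union bound, polynomially many such estimates hold simultaneously. They can be added, and they can be multiplied if the right-hand sides are bounded by powers of $N$, as they always will be.

Call a process $f:[0,1]\to L^2$ \emph{tame} if it is adapted, right-continuous and divergence-free, and if for a fixed constant $A$ its Fourier transform is supported in $\{|\xi|\le N^A\}$ and $\|f\|_\infty+\TV(f)\le N^A$ almost surely. Here $\|f\|_\infty=\sup_t\|f_t\|$, and $\TV$ is the total variation in time. Constants may depend on $A$. We write $\|\cdot\|_{L^2_t}$ for the norm of $L^2([0,1];L^2)$. For $j\ge0$ put
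$$
f^{(j)}_t=f_{2^{-j}\lfloor2^jt\rfloor},\qquad [f]_j^2=\sum_{i=0}^{2^j-1}\|f_{(i+1)2^{-j}}-f_{i2^{-j}}\|^2,\qquad \|f\|_X=\|f\|_\infty+\sup_{j\ge0}[f]_j.
$$
The process $f^{(j)}-f^{(j-1)}$ is constant on each interval $[i2^{-j},(i+1)2^{-j})$. The squared norms of its values on these intervals have sum at most $[f]_j^2$. Hence
\begin{equation}\label{Xfacts}
\|f-f^{(j)}\|_{L^2_t}\le C2^{-j/2}\sup_{l>j}[f]_l.
\end{equation}
We also have $\|f^{(j)}\|_X\le\|f\|_X$ and $\|f\one_{[0,T)}\|_X\le2\|f\|_X$ for every stopping time $T$. Put
$$
\pi(f,g)=\|f\|_X\|g\|_\infty+\|f\|_\infty\|g\|_X.
$$

Choose measurable unit vectors $\bn_\pm(\xi)\in\mathbb C^3$ with $i\xi\times\bn_\pm=\pm|\xi|\bn_\pm$. A divergence-free field has the orthogonal decomposition $\hat f=\hat f^+\bn_++\hat f^-\bn_-$. The operator $S(w)$ multiplies $\hat f^\pm$ by $e^{\mp iw\cdot\omega(\xi)}$, where
$$
\omega(\xi)=|\xi|\xi.
$$
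Fix signs $\iota_1,\iota_2,\iota_3$, and let
$$
\Omega_\zeta(\xi)=\iota_1\omega(\xi)+\iota_2\omega(\zeta-\xi),\qquad \Phi=\iota_1\omega(\xi_1)+\iota_2\omega(\xi_2)+\iota_3\omega(\xi_3).
$$
For deterministic measurable symbols $m$ and $\mathfrak m$ define
\begin{align*}
\cB_w(f,g)(\zeta)&=\int m(\xi,\zeta-\xi)e^{-iw\cdot\Omega_\zeta(\xi)}\hat f^{\iota_1}(\xi)\hat g^{\iota_2}(\zeta-\xi)\,d\xi,\\
\Lambda_w(f,g,h)&=\int_{\xi_1+\xi_2+\xi_3=0}\mathfrak m\,e^{-iw\cdot\Phi}\hat f^{\iota_1}(\xi_1)\hat g^{\iota_2}(\xi_2)\hat h^{\iota_3}(\xi_3)\,d\xi_1d\xi_2.
\end{align*}
The admissible size of the symbols is described by
$$
\rho(\xi,\xi')=1+\min_\pm|\xi\pm\xi'|,\qquad \rho_*=\min(\rho,1+|\xi|,1+|\xi'|),\qquad \gamma(\xi,\xi')=\rho\,\rho_*^{-1/2}.
$$
Note that $\gamma\ge\rho^{1/2}\ge1$. We abbreviate $\gamma_{ij}=\gamma(\xi_i,\xi_j)$.

\begin{theorem}[Bilinear estimate]\label{T:bil}
If $|m|\le\gamma$ and $f,g$ are tame, then
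$$
\|\cB_{W_t}(f_t,g_t)\|_{L^2_t}\prec\pi(f,g).
$$
\end{theorem}

\begin{theorem}[Trilinear sewing estimate]\label{T:tri}
Let $R\ge1$ and $\Gamma,\vartheta>0$ be deterministic and bounded by a fixed power of $N$. Suppose that $\mathfrak m$ vanishes outside $\{1+|\Phi|\ge R\}$ and that
\begin{equation}\label{symb}
|\mathfrak m|\le\Gamma R\min(\gamma_{12},\gamma_{23},\vartheta\gamma_{13}).
\end{equation}
Then for tame $f,g,h$,
\begin{equation}\label{tri}
\int_0^1\Lambda_{W_t}(f_t,g_t,h_t)\,dt\prec\Gamma\Big(\|f\|_X\pi(g,h)+\|h\|_X\pi(f,g)+\vartheta G\,\pi(f,h)\Big),
\end{equation}
where $G=\|g\|_X$. If $g$ is Lipschitz in time, with a constant bounded by a fixed power of $N$, then one may instead take $G=R^{-1}\|\dot g\|_{L^2_t}$.
\end{theorem}

\subsection{Proofs of the sewing estimates}

We begin with constant profiles.

\begin{lemma}\label{L:frozen}
Let $|m|\le\gamma$, and let $f,g$ be deterministic divergence-free fields with frequencies at most $N^A$. For all $a\in\R^3$ and all integers $q\ge1$,
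$$
\E\Big(\int_0^1\|\cB_{a+W_t}(f,g)\|^2dt\Big)^q\le q!\,\big(C(\log N)^5\|f\|^2\|g\|^2\big)^q.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L:BM}(i) it suffices to take $q=1$. Split $m$ into $O((\log N)^2)$ pieces on which $r\le\rho<2r$ and $l\le\rho_*<2l$, with $r,l$ dyadic. On such a piece $|m|^2\le Cr^2/l$. We shall bound its contribution by $C\log N\,\|f\|^2\|g\|^2$.

Partition frequency space into cubes of side $c_0r$, where $c_0$ is a small absolute constant. Since $\rho<2r$, each cube interacts with a bounded number of cubes. By the triangle and Cauchy--Schwarz inequalities, we may assume that $\hat f$ is supported in one cube $\mathcal Q$. Let $E_\zeta$ be the set of $\xi\in\mathcal Q$ for which $(\xi,\zeta-\xi)$ lies in the chosen piece. Expand the square and use
$$
\int_0^1|\E e^{-i(a+W_t)\cdot z}|\,dt\le\frac C{1+|z|^2}.
$$
By Schur's test for each fixed $\zeta$, it remains to show that
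\begin{equation}\label{schur}
\sup_{\zeta,z\in\R^3}\int_{E_\zeta}\frac{d\xi}{1+|\Omega_\zeta(\xi)-z|^2}\le C\,\frac l{r^2}\log N.
\end{equation}

This is clear for $r\le2$. Let $r\ge4$ and $\xi_0\in E_\zeta$. By Lemma~\ref{L:H} there is a two-dimensional subspace $\mathcal P$ on which $|D\Omega_\zeta(\xi_0)y|\ge cr|y|$. The matrix $D\Omega_\zeta$ is Lipschitz with an absolute constant. So, for $c_0$ small,
$$
|\Omega_\zeta(\xi)-\Omega_\zeta(\xi')|\ge\tfrac c2\,r|\xi-\xi'|\qquad\text{if }\xi,\xi'\in\mathcal Q,\ \xi-\xi'\in\mathcal P.
$$
On each slice of $\mathcal Q$ parallel to $\mathcal P$, the set $\{|\Omega_\zeta-z|\le\lambda\}$ therefore has area at most $C\min(\lambda^2r^{-2},r^2)$. Summing over dyadic $\lambda$, we bound the integral over the slice by $Cr^{-2}\log N$. Finally, $E_\zeta$ is covered by two balls of radius $Cl$. Indeed, either $l\ge r/2$, or every $\xi\in E_\zeta$ satisfies $\min(|\xi|,|\zeta-\xi|)\le2l$. Integration over the slices gives \eqref{schur}.
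\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bil}]
Fix $D$. By \eqref{Xfacts} and tameness, replacing $f,g$ by $f^{(J)},g^{(J)}$ causes an error smaller than $N^{-D}$ for some $J\le C_D\log N$. Write
$$
\cB(f^{(J)},g^{(J)})=\cB(f^{(0)},g^{(0)})+\sum_{j=1}^J\Big(\cB(f^{(j)}-f^{(j-1)},g^{(j)})+\cB(f^{(j-1)},g^{(j)}-g^{(j-1)})\Big).
$$
On a dyadic interval $I=[u,u+2^{-j})$, the arguments $f',g'$ of a term of level $j$ are constant and $\F_u$-measurable. Apply Lemma~\ref{L:frozen} conditionally on $\F_u$, and then Markov's inequality. We get
$$
\int_I\|\cB_{W_t}(f',g')\|^2dt\prec\|f'\|^2\|g'\|^2.
$$
There are polynomially many intervals, so these bounds hold simultaneously. Summing over the intervals of level $j$, we bound the $L^2_t$ norms of the two terms of that level by $[f]_j\|g\|_\infty$ and $\|f\|_\infty[g]_j$. The sum over $j$ costs a factor $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tri}]
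We can apply the Cauchy--Schwarz inequality in any one of the three frequencies, and Theorem~\ref{T:bil} to the other two. In view of \eqref{symb}, this gives three bounds for any tame processes $f',g',h'$:
\begin{equation}\label{three}
\int_0^1|\Lambda_{W_t}(f'_t,g'_t,h'_t)|\,dt\prec
\begin{cases}
\Gamma R\,\|f'\|_{L^2_t}\,\pi(g',h'),\\
\Gamma R\vartheta\,\|g'\|_{L^2_t}\,\pi(f',h'),\\
\Gamma R\,\|h'\|_{L^2_t}\,\pi(f',g').
\end{cases}
\end{equation}
Fix $\eps>0$. It suffices to prove \eqref{tri} with an extra factor $N^\eps$. If $R\le N^\eps$, this is the last bound in \eqref{three}. Otherwise choose $\delta=2^{-j}$ with $\frac12N^{2\eps}<\delta R^2\le N^{2\eps}$, and put $t_i=i\delta$.

\textit{Step 1: freezing with a delay.} Define $\bar f_t=f_{t_{(i-1)\vee0}}$ for $t\in[t_i,t_{i+1})\cap[0,1]$, and define $\bar g,\bar h$ likewise. These processes are tame. The values of $\bar f-f^{(j)}$ at the points $t_i$ have squared norms with sum $[f]_j^2$. Together with \eqref{Xfacts}, this gives
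$$
\|\bar f\|_\infty\le\|f\|_\infty,\qquad\|\bar f\|_X\le C\|f\|_X,\qquad R\|f-\bar f\|_{L^2_t}\le CN^\eps\|f\|_X,
$$
and the same holds for $g,h$. In the Lipschitz case we also have
$$
R\|g-\bar g\|_{L^2_t}\le2R\delta\|\dot g\|_{L^2_t}\le2N^{2\eps}R^{-1}\|\dot g\|_{L^2_t}.
$$
Now write
$$
\Lambda(f,g,h)-\Lambda(\bar f,\bar g,\bar h)=\Lambda(f-\bar f,g,h)+\Lambda(\bar f,g-\bar g,h)+\Lambda(\bar f,\bar g,h-\bar h)
$$
and apply the three bounds of \eqref{three} in order. The integral of this difference is dominated by $N^{2\eps}$ times the right-hand side of \eqref{tri}. This is enough, since $\eps$ is arbitrary.

\textit{Step 2: the frozen integral.} Put $Y_i=\int_{t_i}^{t_{i+1}}\Lambda_{W_t}(\bar f_t,\bar g_t,\bar h_t)\,dt$. Let $\cB$ have the symbol $\mathfrak m/(\Gamma R)$ in the variables $\xi_1,\xi_2$. Then
\begin{equation}\label{Yi}
|Y_i|^2\le CN^{2\eps}\Gamma^2\|\bar h_{t_i}\|^2\int_{t_i}^{t_{i+1}}\|\cB_{W_t}(\bar f_t,\bar g_t)\|^2dt.
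\end{equation}
By Theorem~\ref{T:bil},
\begin{equation}\label{Ysq}
\Big(\sum_i|Y_i|^2\Big)^{1/2}\prec N^\eps\Gamma\|h\|_\infty\pi(f,g).
\end{equation}
In particular, this bounds $Y_0$.

For $i\ge1$ the three frozen arguments are $\F_{t_{i-1}}$-measurable. For $t\ge t_i$, on the support of $\mathfrak m$,
$$
\big|\E[e^{-iW_t\cdot\Phi}\mid\F_{t_{i-1}}]\big|\le e^{-\delta|\Phi|^2/2}\le e^{-cN^{2\eps}}.
$$
Thus $|\E[Y_i\mid\F_{t_{i-1}}]|\le N^Ce^{-cN^{2\eps}}$, which is negligible. The variables $Y_i-\E[Y_i\mid\F_{t_{i-1}}]$ form two martingale difference sequences, one for each parity of $i$. By \eqref{Yi} and Lemma~\ref{L:frozen}, their conditional $L^q$ norms given $\F_{t_{i-1}}$ are at most $C_qa_i$, where
$$
a_i=N^\eps(\log N)^3\,\Gamma\,\|f_{t_{i-1}}\|\,\|g_{t_{i-1}}\|\,\|h_{t_{i-1}}\|.
$$
Lemma~\ref{L:mart} and \eqref{Ysq} now give $\sum_iY_i\prec N^\eps\Gamma\|h\|_\infty\pi(f,g)$.
\end{proof}

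\section{Proofs of key propositions}\label{S:5}

We first fix the notation for the proof of Proposition~\ref{P:flux} and state the regularity lemmas that it needs. Let $N,T,v$ be as in that proposition. We may assume that $N$ is large, since bounded $N$ are covered by enlarging $C_D$. Put
$$
B_t=S_tv_t,\qquad v_K=P_Kv,\qquad \sx_K=\|v_K\|_X,\qquad \cA_K=\{K/2\le|\xi|\le2K\}.
$$
Write $K'\sim K$ if $K/4\le K'\le4K$, and let $\wt P_K=\sum_{K'\sim K}P_{K'}$. The symbol of $\wt P_K$ equals one for $K/4\le|\xi|\le4K$.

By \eqref{basic}, Bernstein's inequality and the bound $\|B_t\|_{H^s}\le N^{2s}$, we have
$$
\|P_K\cN(B_t)\|\le C\min(K^{7/2},N^{4s}K^{-1}).
$$
Also $\|e^{-t\cD}P_Kf\|\le Ce^{-cd_Kt}\|P_Kf\|$ for $t\le1$. So Duhamel's formula bounds $\|v_K\|_\infty+d_K\int_0^1\|v_K\|dt$ by a constant times the same minimum. With \eqref{stopped} this gives
\begin{equation}\label{crude}
\sx_K\le\|v_K\|_\infty+\TV(v_K)\le C\min(K^{7/2},N^{4s}K^{-1}),\qquad\|\dot v_K\|_\infty\le CK^4.
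\end{equation}
In particular, $v_K$ is tame if $K$ is at most a fixed power of $N$, and
\begin{equation}\label{veryhigh}
\sx_K\le N^{-s-1}\qquad\text{for }K>K^*:=N^{5s+2}.
\end{equation}

Let $\tau\in[N^{-1},1]$ be a number with $\tau^{-1}$ dyadic, to be chosen below. Define
$$
\be_K=N^{-s-1}+\sup_{K'\ge K}\se_{K'},\qquad\Theta=\tau^{-4}+\sup_K\sx_K,\qquad\sz_K=\sup_{K'\ge K}\sx_{K'}+\Theta\,\be_K.
$$
The sequences $\be_K$ and $\sz_K$ are nonincreasing, and $\sz_K\le C\Theta\le N^C$.

Fix a nonzero Schwartz function $\chi\ge0$ whose Fourier transform is supported in the unit ball. Define the adapted weight
$$
V_t=\chi*\mu_t,\qquad\mu_t=\la\cdot\ra^{-4}*\Big(|B_0|+\int_0^t|B_r|^2dr\Big).
$$
We have $0\le\mu_t\le\mu_1$ and $\|\mu_1\|_{L^1}\le C$. The function $\chi*\la\cdot\ra^{-4}$ is comparable to $\la\cdot\ra^{-4}$, and its derivatives are bounded by multiples of $\la\cdot\ra^{-4}$. Therefore
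\begin{equation}\label{V}
0<V_t\le C,\qquad|\partial^\alpha V_t|\le C_\alpha V_t,\qquad V_t(x)\le C\la x-y\ra^4V_t(y).
\end{equation}
Write $\|f\|_{V_t}=\|V_t^{1/2}f\|$. For $K\ge4$, let $P_K^\pm$ be $P_K$ composed with the orthogonal projection onto $\bn_\pm(\xi)$ in Fourier space. These operators are self-adjoint, have smooth symbols and preserve real fields. Put
$$
\sy_K^2=K^2\sum_\pm\int_0^1\|P_K^\pm B_t\|_{V_t}^2dt,\qquad
\Psi_{a,t}=K^2\sum_\pm\int_a^tS_r^{-1}P_K^\pm V_rP_K^\pm S_r\,dr.
$$
We suppress the dependence of $\Psi$ on $K$. Note that $0\le\Psi_{a,t}\le\Psi_{0,1}$.

\begin{lemma}[High frequencies]\label{L:high}
Let $32M\le K\le N^{6s}$, and let $h$ be tame with Fourier support in $\cA_K$. Then
$$
\sup_{t\le1}\Big|\int_0^{t\wedge T}\la\cN(P_{>M}B_r),S_rh_r\ra\,dr\Big|\prec M^{-1/2}\,\sz_{K/32}\big(\|h\|_X+\Theta\|h\|_\infty\big).
$$
\end{lemma}

\begin{lemma}[Local smoothing]\label{L:smooth}
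Let $4\le K\le N^{6s}$. Then $\|\Psi_{0,1}\|_{L^2\to L^2}\prec1$, and for tame $f$
$$
K^2\sum_\pm\int_0^1\|P_K^\pm S_tf_t\|_{V_t}^2dt\prec\|f\|_X^2.
$$
\end{lemma}

\begin{lemma}[Low frequencies]\label{L:low}
There is an absolute integer $p\ge1$ with the following property. Let $32M\le K\le N^{6s}$, and put $\cR_t=\cN(B_t)-\cN(P_{>M}B_t)$ and $u_t=\wt P_KB_t$. There is a random variable $\Xi\prec M^p$ such that for all $t\le1$:
\begin{enumerate}
\item[\rm(i)] $|\la\cR_t,g\ra|\le\Xi K^2\|u_t\|_{V_t}\|g\|_{V_t}$ for every $g$ with Fourier support in $\cA_K$;
\item[\rm(ii)] $|\la\cR_t,P_K^2B_t\ra|\le\Xi K\|u_t\|_{V_t}^2$;
\item[\rm(iii)] $|\la\cR_t,S_t\Psi_{a,t}v_t\ra|\le\Xi(\tau^{1/2}K^2+K)\|u_t\|_{V_t}^2$ whenever $0\le a\le t\le a+\tau$.
\end{enumerate}
\end{lemma}

These lemmas are proved in Section~\ref{S:6}. Lemma~\ref{L:smooth}, applied at frequency $K'$ to $f=\wt P_{K'}v$, gives $\sy_{K'}\prec\sz_{K'/4}$. Hence, for $32\le K\le4K^*$,
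\begin{equation}\label{uV}
K^2\int_0^1\|\wt P_KB_t\|_{V_t}^2dt\le C\sum_{K'\sim K}\sy_{K'}^2\prec\sz_{K/16}^2.
\end{equation}

\subsection{Proof of Proposition~\ref{P:reg}}

For $r\ge0$, Bony's decomposition \cite[Chapter 2]{BCD} gives
$$
\|fg\|_{H^{r-7/4}}\le C\big(\|f\|\,\|g\|_{H^r}+\|f\|_{H^r}\|g\|\big).
$$
For $r=0$ this is just the embedding $L^1\subset H^{-7/4}$. By \eqref{basic}, the same expression bounds $\|\cN(f,g)\|_{H^{r-15/4}}$ for divergence-free $f,g$. For $t\le1$, the norm of $e^{-t\cD}$ from $H^{r-15/4}$ to $H^r$ is at most $C_\nu t^{-15/16}$, which is integrable. The operators $S_t$ are isometries.

Use these bounds with $r=0$ and $r=s$. They show that the Picard iteration for the mild form of \eqref{reg} converges in $C([0,t_0];H^s)$, where $t_0>0$ depends only on $\nu$, $s$ and an upper bound for $\|B_0\|$. The iterates are adapted and divergence-free. By \eqref{basic} the $L^2$ norm does not increase, so the construction can be repeated up to time $1$. \qed

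\subsection{Proof of Proposition~\ref{P:flux}}

Let $\kappa^{-1}=18(p+1)(2p+1)(4p+1)$, and let $L$ be the largest dyadic integer not exceeding $N^\kappa$. We use three thresholds and one time scale:
$$
M_1=L,\qquad M_2=L^{4p+1},\qquad\tau=M_2^{-(2p+1)},\qquad M_3=\tau^{-18}.
$$
They satisfy
\begin{equation}\label{param}
M_2^p\tau^{1/2}=M_2^{-1/2},\qquad L^pM_2^{-1/4}=L^{-1/4},\qquad L^p\le\tau^{-1/2},\qquad M_3^{p+1}\le N.
\end{equation}

\textit{Step 1.} We show that for $\tau^{-1}\le K\le4K^*$,
\begin{equation}\label{step1}
\sy_K\prec\tau^{-1/2}\be_{K/4}+M_2^{-1/4}\sz_{K/32}.
\end{equation}
Let $a(t)=\tau\lfloor t/\tau\rfloor$, $f=\wt P_Kv$ and $h_t=\Psi_{a(t),t}v_t=\Psi_{a(t),t}f_t$. The process $h$ is tame, and $\|h\|_\infty\prec\be_{K/4}$ by Lemma~\ref{L:smooth}.

To bound $[h]_j$, consider the dyadic intervals $(r,r']$ of length $2^{-j}$. At most $\tau^{-1}$ of them contain a multiple of $\tau$. These contribute at most $4\tau^{-1}\|h\|_\infty^2$ to $[h]_j^2$. On the others,
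$$
h_{r'}-h_r=\Psi_{a(r),r'}(f_{r'}-f_r)+\Psi_{r,r'}f_r,\qquad
\|\Psi_{r,r'}f_r\|^2\le\|\Psi_{0,1}\|\la\Psi_{r,r'}f_r,f_r\ra.
$$
Summing the last scalar product over the intervals, we get at most
$$
K^2\sum_\pm\int_0^1\|P_K^\pm S_tf^{(j)}_t\|_{V_t}^2dt\prec\|f\|_X^2.
$$
Between consecutive multiples of $\tau$, the process $h$ is Lipschitz with constant at most $N^C$. So for $j\ge C_D\log N$ the second kind of interval contributes less than $N^{-D}$, and the bound holds for all $j$ simultaneously. Since $\tau^{-1/2}\le\Theta$, we obtain
\begin{equation}\label{hX}
\|h\|_X+\Theta\|h\|_\infty\prec\sz_{K/4}.
\end{equation}

Between consecutive multiples of $\tau$ we have
$$
\frac d{dt}\la\Psi_{a(t),t}v_t,v_t\ra=K^2\sum_\pm\|P_K^\pm B_t\|_{V_t}^2+2\la\dot v_t,h_t\ra.
$$
Integrate over these intervals and use \eqref{stopped}. This gives
$$
\sy_K^2\le C\|\Psi_{0,1}\|\big(\tau^{-1}\|f\|_\infty^2+d_K\|f\|_{L^2_t}^2\big)+2\Big|\int_0^T\la\cN(B_t),S_th_t\ra\,dt\Big|.
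$$
The first term is dominated by $\tau^{-1}\be_{K/4}^2$. Split the nonlinearity at $M=M_2$. By Lemma~\ref{L:high} and \eqref{hX}, the high part is dominated by $M_2^{-1/2}\sz_{K/32}^2$. By Lemma~\ref{L:low}(iii), \eqref{uV} and $K^{-1}\le\tau$, the low part is dominated by $M_2^p\tau^{1/2}\sz_{K/16}^2$. Now \eqref{step1} follows from \eqref{param}.

\textit{Step 2.} We show that for $4\tau^{-1}\le K\le K^*$,
\begin{equation}\label{step2}
\sx_K\prec\tau^{-1}\be_{K/128}+L^{-1/4}\sz_{K/128}.
\end{equation}
Let $j_0$ be the smallest $j\ge0$ with $2^{-j}d_K\le1$. If $j<j_0$, then $2^{j_0}<2d_K$. Bounding each increment by the values at its endpoints and using \eqref{Xfacts}, we get
$$
[v_K]_j^2\le4\|v_K\|_\infty^2+4\cdot2^{j_0}\|v_K^{(j_0)}\|_{L^2_t}^2\le C\se_K^2+C\sup_{l>j_0}[v_K]_l^2.
$$
So it suffices to bound $[v_K]_j$ for $j\ge j_0$. By \eqref{crude} we have $[v_K]_j\le CK^42^{-j/2}$, so again only logarithmically many $j$ matter. Expanding the squares gives
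$$
[v_K]_j^2=\|P_Kv_1\|^2-\|P_Kv_0\|^2-2\int_0^1\la\dot v_K,v_K^{(j)}\ra\,dt,
$$
where $v_0,v_1$ are the values of $v$ at times $0$ and $1$. For $j\ge j_0$, the dissipative part of the integral is at most
$$
Cd_K\|v_K\|_{L^2_t}\big(\|v_K\|_{L^2_t}+2^{-j/2}\sx_K\big)\le C(\se_K^2+\se_K\sx_K).
$$
The nonlinear part is $\int_0^T\la\cN(B_t),S_th_t\ra dt$ with $h=P_Kv_K^{(j)}$. This process is tame, and $\|h\|_X+\Theta\|h\|_\infty\le\sz_K$. Split the nonlinearity at $M=M_1$. Apply Lemma~\ref{L:high} to the high part. For the low part use Lemma~\ref{L:low}(i), the first inequality in \eqref{uV}, and Lemma~\ref{L:smooth} with $f=v_K^{(j)}$. Altogether,
$$
\sx_K^2\prec\se_K^2+\se_K\sx_K+L^p\,\sx_K\sum_{K'\sim K}\sy_{K'}+L^{-1/2}\sz_{K/32}^2.
$$
Hence $\sx_K\prec\se_K+L^p\sum_{K'\sim K}\sy_{K'}+L^{-1/4}\sz_{K/32}$. Inserting \eqref{step1} and using \eqref{param}, we obtain \eqref{step2}.

\textit{Step 3.} By \eqref{veryhigh}, the bound \eqref{step2} holds deterministically for $K>K^*$. So it holds simultaneously for all $K\ge4\tau^{-1}$. For smaller $K$, \eqref{crude} gives $\sx_K\le C\tau^{-4}$. Taking the supremum over $K$, we find $\Theta\prec\tau^{-4}+L^{-1/4}\Theta$. Since $L\ge N^\kappa/2$ and $\Theta$ is finite, this implies
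$$
\Theta\prec\tau^{-4}.
$$
Using \eqref{step2} once more, we get
$$
\sz_K\prec\tau^{-4}\be_{K/128}+L^{-1/4}\sz_{K/128},\qquad K\ge4\tau^{-1}.
$$
Fix $n=n(s)$ such that $L^{-n/4}\le N^{-s-1}$ for large $N$. Iterate the last estimate $n$ times, starting from $K=N/32$. The final remainder is at most $CN^{-s-1}\Theta$, while $\be_K\ge N^{-s-1}$ for all $K$. With $c_1=2^{-5-7n}$ we conclude that
\begin{equation}\label{step3}
\sz_{N/32}\prec\tau^{-4}\be_{c_1N}.
\end{equation}

\textit{Step 4.} Testing \eqref{stopped} with $h=P_N^2v$ gives
$$
\se_N^2\le C\|P_NB_0\|^2+C\sup_{t\le1}\Big|\int_0^{t\wedge T}\la\cN(B_r),P_N^2B_r\ra\,dr\Big|.
$$
Here $\|h\|_X+\Theta\|h\|_\infty\le\sz_N$. Split the nonlinearity at $M=M_3\le N^{1/2}$. By Lemma~\ref{L:high}, Lemma~\ref{L:low}(ii) and \eqref{uV}, the supremum is dominated by
$$
\big(M_3^{-1/2}+M_3^pN^{-1}\big)\sz_{N/32}^2\le2\tau^9\sz_{N/32}^2\prec\tau\,\be_{c_1N}^2,
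$$
where we used \eqref{param} and \eqref{step3}. Since $\tau\le CN^{-2\kappa}$, this proves \eqref{flux}. \qed

\section{Proofs of regularity lemmas}\label{S:6}

\subsection{Proof of Lemma~\ref{L:high}}

The integrand is bounded by a power of $N$, so it suffices to consider $t$ in a grid of polynomial size. For a fixed $t$ we replace $h$ by $h\one_{[0,t\wedge T)}$ and integrate over $[0,1]$.

Write $P_{>M}B=\sum_{K'>M}Sv_{K'}$. The terms with $K'>N^{12s}$ have total $H^2$ norm at most $CN^{-10s}$. By \eqref{basic}, removing them changes the nonlinearity by at most $CN^{-8s}$ in $L^2$. This is less than $M^{-1/2}\sz_{K/32}$. There remain $O((\log N)^2)$ terms
$$
I=\int_0^1\la\cN(S_tf_t,S_tg_t),S_th_t\ra\,dt,\qquad f=v_{K_1},\quad g=v_{K_2},
$$
and by symmetry we may assume $K_1\ge K_2>M$. Put $\lambda_i=\iota_i|\xi_i|$. By Plancherel's theorem, $I$ is a sum over the signs of integrals $\int_0^1\Lambda_{W_t}(f_t,g_t,h_t)dt$. Up to a constant factor, the symbol is
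$$
\mathfrak m=\lambda_3(\lambda_1-\lambda_2)\det\big(\bn_{\iota_1}(\xi_1),\bn_{\iota_2}(\xi_2),\bn_{\iota_3}(\xi_3)\big),
$$
restricted to $\cA_{K_1}\times\cA_{K_2}\times\cA_K$. We claim that Theorem~\ref{T:tri} applies with
\begin{equation}\label{claim}
\Gamma\le CM^{-1/2},\qquad\vartheta G\prec\Theta,\qquad K_1\ge K/32.
\end{equation}
This suffices. Indeed, we then have $\|f\|_X+\Theta\|f\|_\infty\le\sz_{K/32}$, $\|g\|_\infty\le C$ and $\|g\|_X\le\Theta$. So each of the three terms in the bracket in \eqref{tri} is dominated by $\sz_{K/32}(\|h\|_X+\Theta\|h\|_\infty)$.

\textit{Case 1: $K_2\ge K/32$.} All three frequencies are at least $K/64$, and $|\lambda_3|\le2K$. By Lemma~\ref{L:triad}, for every pair $i\ne j$,
$$
|\mathfrak m|\le C|\Phi|\min\big(1,\rho(\xi_i,\xi_j)/K\big)\le CK^{-1/2}|\Phi|\gamma_{ij}.
$$
Split $\mathfrak m$ into $O(\log N)$ pieces with $R\le1+|\Phi|<2R$. Each piece satisfies \eqref{symb} with $\Gamma=CK^{-1/2}$ and $\vartheta=1$. We take $G=\|g\|_X\le\Theta$.

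\textit{Case 2: $K_2<K/32$.} Now $K_2/2\le|\xi_2|\le K/32$, and $I$ vanishes unless $K_1\sim K$. Since $|\lambda_3-\lambda_2|\ge K/4$, Lemma~\ref{L:triad}(i) gives $|\Phi|\ge R:=KK_2/16$. Moreover,
$$
|\mathfrak m|\le CK^2,\qquad\gamma_{12},\gamma_{23}\ge cKK_2^{-1/2},\qquad\gamma_{13}\ge cK_2^{1/2}.
$$
So \eqref{symb} holds with $\Gamma=CK_2^{-1/2}$ and $\vartheta=K/K_2$. We take $G=R^{-1}\|\dot g\|_{L^2_t}$. By \eqref{stopped}, \eqref{basic} and \eqref{energynu},
$$
\vartheta G=16K_2^{-2}\|\dot v_{K_2}\|_{L^2_t}\le C+C\|B\otimes B\|_{L^2_t}.
$$
In $B\otimes B$ we again discard the frequencies above $N^{12s}$. The Fourier transform of each entry of $Sv_{K'}\otimes Sv_{K''}$ is a sum of four expressions $\cB_{W_t}$ with bounded symbols. Since $\gamma\ge1$ and $\pi(v_{K'},v_{K''})\le C\Theta$, Theorem~\ref{T:bil} gives $\|B\otimes B\|_{L^2_t}\prec\Theta$. This proves \eqref{claim}. \qed

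\subsection{Proof of Lemmas~\ref{L:smooth} and~\ref{L:low}}

For a matrix-valued symbol $q(x,\xi)$, let $\Op(q)$ be the operator with kernel
$$
k_q(x,y)=(2\pi)^{-3}\int e^{i(x-y)\cdot\xi}q(x,\xi)\,d\xi.
$$
Write $|q|_*$ for the supremum of its derivatives of order at most $n_0$, where $n_0$ is the integer of Lemma~\ref{L:CV}. Put $Q_{a,t}=S_t\Psi_{a,t}S_t^{-1}$.

\begin{lemma}\label{L:symbol}
Let $4\le K\le N^{6s}$. There is a random variable $\Xi_0\prec1$ such that, for all $0\le a\le t\le1$,
$$
Q_{a,t}=\Op(q),\qquad[Q_{a,t},A_j]=K\Op(q_j),\qquad|q|_*+|q_j|_*\le\Xi_0,
$$
with symbols supported in $\xi\in\cA_K$. If $t-a\le\tau$, then also $|\nabla_\xi q|_*\le\Xi_0(\tau^{1/2}+K^{-1})$.
\end{lemma}

\begin{proof}
Let $\varphi^\pm$ be the symbol of $P_K^\pm$. Since $V_r=\chi*\mu_r$,
$$
q(x,\xi)=K^2\sum_\pm\int_a^t\!\!\int\mu_r(y)\,\psi^\pm(x-y,\xi;W_t-W_r)\,dy\,dr,
$$
where
$$
\psi^\pm(z,\xi;w)=(2\pi)^{-3}\int\hat\chi(\ell)\,e^{i\ell\cdot z\mp iw\cdot(\omega(\xi+\ell)-\omega(\xi))}\varphi^\pm(\xi+\ell)\varphi^\pm(\xi)\,d\ell.
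$$
Here $|\ell|\le1$ and $|\xi|\ge2$. All derivatives of $\omega$ of order at least two are bounded outside the unit ball, and all derivatives of $\varphi^\pm$ of positive order are $O(K^{-1})$. So differentiation in $\xi$ produces a factor $O(|w|+K^{-1})$.

After differentiating, write $\omega(\xi+\ell)-\omega(\xi)=H(\xi)\ell+\varrho(\xi,\ell)$, where $H=D\omega$. The remainder $\varrho$ and all its derivatives are bounded. Four integrations by parts in $\ell$ give
$$
|\partial_z^\alpha\partial_\xi^\beta\psi^\pm(z,\xi;w)|\le C_{\alpha,\beta}\la w\ra^{|\beta|+4}(|w|+K^{-1})^{1\wedge|\beta|}\la z\mp H(\xi)w\ra^{-4}.
$$
On $\cA_K$ we have $H(\xi)\ge K/2$. Hence, by Lemma~\ref{L:BM}(ii),
$$
\sup_{z,\xi,t}K^2\int_0^1\la z\mp H(\xi)(W_t-W_r)\ra^{-4}dr\le CK^2\sup_{z'}\int_0^1\la K(W_r-z')\ra^{-4}dr\prec1.
$$
The bounds for $q$ and $\nabla_\xi q$ now follow from $\mu_r\le\mu_1$, $\|\mu_1\|_{L^1}\le C$ and Lemma~\ref{L:BM}(iii).

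On the range of $\varphi^\pm(\xi)$, the operator $A_j$ acts as $\pm i\omega_j(\xi)$. Taking the commutator with $A_j$ therefore inserts the factor $\pm i(\omega_j(\xi)-\omega_j(\xi+\ell))$ in $\psi^\pm$. This factor and all its derivatives are $O(K)$, which gives the bound for $q_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:smooth}]
Lemmas~\ref{L:symbol} and~\ref{L:CV} give $\|\Psi_{0,1}\|=\|Q_{0,1}\|\prec1$. For every path, every interval $I$ and every $f'\in L^2$,
$$
K^2\sum_\pm\int_I\|P_K^\pm S_tf'\|_{V_t}^2dt\le\|\Psi_{0,1}\|\,\|f'\|^2.
$$
Write $f=f^{(0)}+\sum_{j=1}^J(f^{(j)}-f^{(j-1)})+(f-f^{(J)})$. Apply the last inequality to the $j$th difference on each dyadic interval of level $j$. This bounds its contribution to the norm in question by $\|\Psi_{0,1}\|^{1/2}[f]_j$. The contribution of $f^{(0)}$ is at most $\|\Psi_{0,1}\|^{1/2}\|f\|_\infty$. By \eqref{Xfacts} and \eqref{V}, that of $f-f^{(J)}$ is less than $N^{-D}$ for some $J\le C_D\log N$.
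\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:low}]
Fix $t$, and put $b=P_{\le M}B_t$, $u=u_t$ and $V=V_t$.

\textit{Step 1: a pointwise bound.} By \eqref{stopped} and \eqref{basic},
$$
b=P_{\le M}S(W_t)e^{-t\cD}B_0-\int_0^{t\wedge T}P_{\le M}S(W_t-W_r)e^{-(t-r)\cD}\curl\dv(B_r\otimes B_r)\,dr.
$$
The symbol of $S(w)$ is the exponential of a skew-Hermitian matrix which is linear in $w$ and polynomial in $\xi$. The symbol of $\cD$ is a nonnegative polynomial. So there is an absolute integer $p$ such that, for $|\alpha|\le n_0+4$ and $r\le1$, the kernel of $\partial^\alpha P_{\le M}S(w)e^{-r\cD}$ is bounded by $CM^p\la w\ra^4\la x\ra^{-4}$. Consequently
\begin{equation}\label{bV}
|\partial^\alpha b|\le\beta V\quad\text{for }|\alpha|\le n_0+2,\qquad\beta:=CM^p\big(1+\sup_{r\le1}|W_r|\big)^4\prec M^p.
\end{equation}

\textit{Step 2: proof of {\rm(i)}.} We have $\cR_t=\cN(b)+2\cN(b,P_{>M}B_t)$, and the frequencies of $b$ are at most $K/16$. So $\la\cR_t,g\ra=\la2\cN(b,u),g\ra$ if $g$ has Fourier support in $\cA_K$. Since $b$ and $u$ are divergence-free,
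$$
2\cN(b,u)=-\sum_jb_jA_ju+(\curl u)\cdot\nabla b+(\curl b)\cdot\nabla u-u\cdot\nabla\curl b.
$$
By \eqref{V}, $\|f(\cdot-y)\|_V\le C\la y\ra^2\|f\|_V$. If the frequencies of $f$ are at most $8K$, we can write its derivatives as convolutions and obtain $\|\nabla^kf\|_V\le CK^k\|f\|_V$ for $k=1,2$. With \eqref{bV} this gives (i). It also gives
\begin{equation}\label{principal}
\Big|\la\cR_t,g\ra+\sum_j\la b_jA_ju,g\ra\Big|\le C\beta K\|u\|_V\|g\|_V.
\end{equation}

\textit{Step 3: proof of {\rm(ii)} and {\rm(iii)}.} Let either $Q=P_K^2$ and $\theta=K^{-1}$, or $Q=Q_{a,t}$ and $\theta=\tau^{1/2}+K^{-1}$. We have to bound $\la\cR_t,QB_t\ra$. In both cases $Q$ is self-adjoint, and $QB_t=Qu$ has Fourier support in $\cA_K$. After adding a constant to $\Xi_0$, we also have in both cases
$$
Q=\Op(q),\quad[Q,A_j]=K\Op(q_j),\quad|q|_*+|q_j|_*\le\Xi_0,\quad|\nabla_\xi q|_*\le\Xi_0\theta.
$$
By \eqref{V}, Lemma~\ref{L:CV} applies with $F(x,y)=cV(x)^{1/2}V(y)^{-1/2}$. It gives
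\begin{equation}\label{QV}
\|Qf\|_V\le C\Xi_0\|f\|_V,\qquad\|[Q,A_j]f\|_V\le C\Xi_0K\|f\|_V.
\end{equation}
The kernel of $[Q,b_j]$ is
$$
\sum_l(y_l-x_l)k_q(x,y)\int_0^1\partial_lb_j(x+r(y-x))\,dr,
$$
and $(y_l-x_l)k_q$ is the kernel of $\Op(-i\partial_{\xi_l}q)$. Multiply the last integral by $V(x)^{-1/2}V(y)^{-1/2}$. By \eqref{V} and \eqref{bV}, the product and its derivatives of order at most $n_0$ are bounded by $C\beta\la x-y\ra^4$. So Lemma~\ref{L:CV} also gives
\begin{equation}\label{Qb}
|\la[Q,b_j]f,g\ra|\le C\beta\,\Xi_0\theta\,\|f\|_V\|g\|_V.
\end{equation}

Since $A_j$ is skew-adjoint,
$$
2\la b_jA_ju,Qu\ra=\big\la\big([Q,b_j]A_j+b_j[Q,A_j]+[b_j,A_j]Q\big)u,u\big\ra.
$$
By \eqref{Qb}, the first term is at most $C\beta\Xi_0\theta K^2\|u\|_V^2$. The operator $[b_j,A_j]$ is a first-order differential operator with coefficients bounded by $C\beta V$. So, by \eqref{bV} and \eqref{QV}, the other two terms are at most $C\beta\Xi_0K\|u\|_V^2$. The error in \eqref{principal} for $g=Qu$ obeys the same bound. Thus (ii) and (iii) hold with $\Xi=C\beta(1+\Xi_0)$.
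\end{proof}

\appendix

\section{The whistler dispersion relation}

\begin{lemma}\label{L:H}
The matrix $H(\xi)=D\omega(\xi)=|\xi|I+\xi\otimes\xi/|\xi|$ is symmetric and Lipschitz on $\R^3$, and $H(\xi)\ge|\xi|$. For all $\xi,\xi'$, each of the two matrices $H(\xi)\pm H(\xi')$ has at least two eigenvalues of modulus at least $c\min(|\xi+\xi'|,|\xi-\xi'|)$.
\end{lemma}

\begin{proof}
The first statement is clear, and it implies the claim for the sum, as well as the claim when $\xi$ or $\xi'$ vanishes. For the difference, let $U=\xi\otimes\xi/|\xi|-\xi'\otimes\xi'/|\xi'|$. Its eigenvalues are $\alpha,0,-\beta$, where $\alpha,\beta\ge0$ satisfy
$$
\alpha-\beta=|\xi|-|\xi'|,\qquad\alpha\beta=|\xi||\xi'|\sin^2\theta,
$$
and $\theta$ is the angle between $\xi$ and $\xi'$. So $H(\xi)-H(\xi')=(\alpha-\beta)I+U$ has the eigenvalues $2\alpha-\beta$, $\alpha-\beta$ and $\alpha-2\beta$. Any two of these linear forms are independent. Hence at least two of them have modulus at least $c(\alpha+\beta)$. Finally,
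$$
(\alpha+\beta)^2=(|\xi|-|\xi'|)^2+4|\xi||\xi'|\sin^2\theta\ge(|\xi|-|\xi'|)^2+2|\xi||\xi'|(1-|\cos\theta|),
$$
and the right-hand side equals $\min_\pm|\xi\pm\xi'|^2$.
\end{proof}

\begin{lemma}\label{L:triad}
Let $\xi_1,\xi_2,\xi_3$ be nonzero with sum zero. Put $\lambda_i=\iota_i|\xi_i|$, $\Phi=\sum_i\lambda_i\xi_i$, $\bn_i=\bn_{\iota_i}(\xi_i)$ and $k=\min_i|\xi_i|$. Then
\begin{enumerate}
\item[\rm(i)] $|\Phi|\ge2^{-1/2}\,k\,\max_{i,j}|\lambda_i-\lambda_j|$;
\item[\rm(ii)] $|\det(\bn_1,\bn_2,\bn_3)|\le\min\big(1,2\rho(\xi_i,\xi_j)/k\big)$ for all $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\lambda_1\ge\lambda_2\ge\lambda_3$. Put $a=\lambda_1-\lambda_2$ and $b=\lambda_2-\lambda_3$, so that $\Phi=a\xi_1-b\xi_3$. Since $\lambda_2$ lies between $\lambda_3$ and $\lambda_1$, we have $2\xi_1\cdot\xi_3=\lambda_2^2-\lambda_1^2-\lambda_3^2\le0$. Therefore $|\Phi|^2\ge k^2(a^2+b^2)\ge k^2(a+b)^2/2$.

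(ii) Take $(i,j)=(1,2)$. The determinant has modulus at most $1$, and $|\xi_1+\xi_2|\ge k$. It remains to bound it by $2|\xi_1-\xi_2|/k$. We have $\bn_l\cdot\xi_l=0$ for each $l$, and $\xi_3=-2\xi_1+(\xi_1-\xi_2)=-2\xi_2-(\xi_1-\xi_2)$. So $|\bn_l\cdot\xi_3|\le|\xi_1-\xi_2|$ for $l=1,2$, while $\bn_3\cdot\xi_3=0$. Expand the determinant in an orthonormal basis containing $\xi_3/|\xi_3|$.
\end{proof}

\section{Other auxiliary results}

\begin{lemma}\label{L:BM}
{\rm(i)} If $F\ge0$ is Borel and $\sup_a\E\int_0^1F(a+W_t)dt\le\lambda$, then $\sup_a\E(\int_0^1F(a+W_t)dt)^q\le q!\,\lambda^q$ for all integers $q\ge1$.

{\rm(ii)} For $1\le K\le N^A$ we have $\sup_{a\in\R^3}\int_0^1\la K(W_t-a)\ra^{-4}dt\prec K^{-2}$.

{\rm(iii)} For $N^{-1}\le\tau\le1$ we have $\sup\{|W_t-W_r|:r,t\in[0,1],\,|t-r|\le\tau\}\prec\tau^{1/2}$.
\end{lemma}

\begin{proof}
Part (i) is Khasminskii's lemma: order the $q$ times and apply the Markov property repeatedly. Part (iii) follows from Gaussian tail bounds and a union bound.

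For (ii), the Green function of $W$ gives
$$
\E\int_0^\infty\la K(W_t-a)\ra^{-4}dt=\frac1{2\pi}\int\frac{\la K(w-a)\ra^{-4}}{|w|}\,dw\le CK^{-2}
$$
for every $a$. By (i), the claim holds for each fixed $a$. Hence it holds simultaneously on a $K^{-1}$-net of the ball $\{|a|\le N\}$. Moving $a$ by $K^{-1}$ changes the integral by at most a constant factor. For $|a|>N$ the integral is at most $K^{-4}$ on the event $\{\sup_t|W_t|\le N/2\}$, whose complement is negligible.
\end{proof}

\begin{lemma}\label{L:mart}
Let $(Z_i)_{i\le n}$ be martingale differences for a filtration $(\mathcal G_i)$, and let $a_i\ge0$ be $\mathcal G_{i-1}$-measurable. Suppose that $n,|Z_i|,a_i\le N^A$ and that $\E[|Z_i|^q\mid\mathcal G_{i-1}]\le(C_qa_i)^q$ for every $q\ge2$. Then
$$
\sum_iZ_i\prec\Big(\sum_i|Z_i|^2\Big)^{1/2}+\max_ia_i.
$$
\end{lemma}

\begin{proof}
Fix $\lambda>0$, and let $\theta_i$ be the indicator of the $\mathcal G_{i-1}$-measurable event $\{\sum_{k<i}|Z_k|^2\le\lambda^2,\ a_i\le\lambda\}$. Considering the last index with $\theta_i=1$, we see that $\sum_i\theta_i|Z_i|^2\le\lambda^2+\max_i\theta_i|Z_i|^2$. Burkholder's inequality then gives $\E|\sum_i\theta_iZ_i|^q\le C_q'\,n\lambda^q$ for every $q\ge2$. Hence $\sum_i\theta_iZ_i\prec\lambda$.

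Given $D$, this bound holds simultaneously for all powers of two $\lambda\in[N^{-D},4N^{2A}]$. Choose the smallest of them which is at least $(\sum_i|Z_i|^2)^{1/2}+\max_ia_i$. For this value all $\theta_i$ equal one. Since $D$ is arbitrary, the claim follows.
\end{proof}

\begin{lemma}\label{L:CV}
There are absolute constants $n_0$ and $C$ with the following property. Let $q(x,\xi)$ be smooth and compactly supported in $\xi$. Let $F(x,y)$ be smooth, with $|\partial^\alpha F|\le\la x-y\ra^4$ for $|\alpha|\le n_0$. Then the operator with kernel $F(x,y)k_q(x,y)$ has norm at most $C|q|_*$ on $L^2(\R^3)$.
\end{lemma}

\begin{proof}
We use the Calder\'on--Vaillancourt theorem for amplitudes \cite{CV}. It states that for some absolute $n_0$, and for $a$ compactly supported in $\xi$, the operator with kernel $\int e^{i(x-y)\cdot\xi}a(x,y,\xi)\,d\xi$ has norm at most $C\max_{|\alpha|\le n_0}\|\partial^\alpha a\|_{L^\infty}$ on $L^2(\R^3)$. After integration by parts in $\xi$, our kernel has this form with
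$$
a=(2\pi)^{-3}\la x-y\ra^{-4}F(x,y)(1-\Delta_\xi)^2q(x,\xi).
$$
It remains to increase $n_0$ by $4$.
\end{proof}

\end{document}
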